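\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\U}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CU}{\mathrm{CU}}
\newcommand{\cer}{\mathrm{cer}}
\newcommand{\cel}{\mathrm{cel}}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}

\title{The exponential rank of $C^*$-algebras of finite nuclear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a unital $C^*$-algebra of nuclear dimension $d$ has exponential rank at most $d+1+\eps$. Earlier bounds were confined to special classes, such as homogeneous algebras, algebras of real rank zero and certain simple algebras. For algebras of decomposition rank $d$, we also show that every unitary in the closed commutator subgroup has exponential length at most $2\pi(d+1)$ and is a limit of products of $d+1$ commutators.
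\end{abstract}
\maketitle

Every element of $\U_0(A)$, the identity component of the unitary group of a unital $C^*$-algebra $A$, is a product of exponentials $e^{ih}$ with $h$ self-adjoint. The exponential rank $\cer(A)$ of Phillips and Ringrose (\cite{PR,Ringrose}) records how many factors are needed. One writes $\cer(A)\leq m$ if $m$ factors always suffice, and $\cer(A)\leq m+\eps$ if the products of $m$ exponentials are dense in $\U_0(A)$. Early results, surveyed in \cite{Phillips-survey}, suggested that this invariant is governed by dimension. Phillips showed in \cite{Phillips-howmany} that for fixed $n\geq 2$, the exponential rank of $C(X)\otimes M_n$ is bounded in terms of $\dim(X)$, and that it takes arbitrarily large values as $X$ varies. Lin proved the bound $1+\eps$ for algebras of real rank zero (\cite{Lin-rr0}), and later for separable simple $\mathcal Z$-stable algebras of rational tracial rank at most one (\cite{Lin-Z}). Recently, Elliott, Li and Niu computed the exponential rank for a class of reduced free products (\cite{ELN}).

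Nuclear dimension (\cite{WZ}) and decomposition rank (\cite{KW}) extend covering dimension to nuclear $C^*$-algebras. This raises the problem of whether finite nuclear dimension forces finite exponential rank. As far as we know, this has been open even in nuclear dimension one. The closest earlier result is additive: Robert showed in \cite{Robert} that in nuclear dimension $d$, a self-adjoint element on which all bounded traces vanish is a limit of sums of $d+1$ commutators. The definition of nuclear dimension splits an element into a sum of $d+1$ pieces, and it gives no evident way of splitting a unitary into a product.

We solve the problem here, with a linear bound. Theorem \ref{thm:main} states that every unital $C^*$-algebra $A$ satisfies
\[
 \cer(A)\leq \dimnuc(A)+1+\eps .
\]
There is no assumption on ideals, traces, stable rank or $K$-theory. By Phillips's examples, the dependence on the dimension cannot be removed. Known computations of nuclear dimension now give the following bounds.
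\begin{enumerate}
 \item For any homeomorphism of a compact metrizable space $X$ of dimension $n$, we have $\cer(C(X)\rtimes\Z)\leq 2n^2+6n+5+\eps$, by the estimate of Hirshberg and Wu \cite[Theorem 5.1]{HW}.
 \item The $C^*$-algebra of any virtually polycyclic group has finite exponential rank, by \cite{EW}.
 \item The uniform Roe algebra of a discrete metric space of bounded geometry and asymptotic dimension $n$ has exponential rank at most $n+1+\eps$, by \cite[Theorem 8.5]{WZ}.
 \item Every unital separable simple nuclear $\mathcal Z$-stable $C^*$-algebra has exponential rank at most $2+\eps$, by \cite{CETWW}. The UCT is not needed.
\end{enumerate}

For decomposition rank, the method also controls the size of the exponents. Let $\CU(A)$ be the closure of the commutator subgroup of $\U_0(A)$. In Theorem \ref{thm:dr} we prove that if $\dr(A)\leq d$, then each $u\in\CU(A)$ has exponential length at most $2\pi(d+1)$, and is a limit of products of $d+1$ commutators. The first statement should be compared with the bound $2\pi$ obtained in \cite{Lin-Z} for the simple algebras mentioned above. The second is a multiplicative counterpart of Robert's theorem. Both apply, for instance, to the $C^*$-algebras of finitely generated virtually nilpotent groups (\cite{EGM}). We leave the following open.\\

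\paragraph{\textbf{Question:}} Does Theorem \ref{thm:dr} hold, possibly with other constants, for nuclear dimension? Is exponential rank bounded in terms of real rank?\\

Let us describe the proof, starting with a cone over a matrix algebra. A path of unitary matrices can be perturbed so that its eigenvalues never collide, and then any logarithm of its initial point can be continued along it. This is the classical argument for $C([0,1])\otimes M_n$; see \cite{Phillips-survey}.

An algebra of nuclear dimension $d$ is approximately covered by $d+1$ such cones, and there is an approximately central partition of unity $e_0,\ldots,e_d$ subordinate to them. If the $e_l$ commuted with each other, we could cut a unitary into $d+1$ factors by evaluating a null-homotopy at their partial sums. They need not commute, so we cut only infinitesimally. Suppose that $u=e^{ih_0}\cdots e^{ih_d}$ and that $k$ is small. Up to an error of order $\|k\|^2$, the unitary $e^{ik}$ is the product of $d+1$ unitaries which come from the pieces $e_lk$. After a conjugation, the $l$-th of these lies in the $l$-th cone, where it can be absorbed into $h_l$. This may change $h_l$ a great deal, so the next step requires a new set of cones. However, neither the number of cones nor the error estimate depends on that choice. Taking $N$ steps of size $1/N$ then produces a total error of order $1/N$.

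One difficulty remains. In order to absorb anything into $h_l$, we need $h_l$ to act on the $l$-th cone approximately as a matrix. Finite decomposition rank provides cones on which a whole finite set acts in this way, whereas finite nuclear dimension does not. Fortunately each cone has to accommodate only one self-adjoint element, and this can be arranged by Lin's theorem on almost commuting matrices.

Section \ref{sec:prelim} contains notation and some general lemmas. The facts about paths of matrices are proved in Section \ref{sec:matrices}. We construct the cones in Section \ref{sec:cones} and carry out the absorption in Section \ref{sec:absorb}. The iteration, and with it the proofs of both theorems, is in Section \ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

In what follows, $A$ is a unital $C^*$-algebra, $A_{\sa}$ is its self-adjoint part, and $[x,y]=xy-yx$. We write $A_0$ for the set of elements of $A_{\sa}$ on which all tracial states vanish. An element of a finite dimensional $C^*$-algebra is \emph{traceless} if it has trace zero in each matrix summand. The exponential length of $u\in\U_0(A)$ is
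\[
 \cel(u)=\inf\Big\{\sum_j\|h_j\| \;\Big|\; u=e^{ih_1}\cdots e^{ih_m},\ h_j\in A_{\sa}\Big\}.
\]
It is subadditive and norm continuous. For self-adjoint $a$ and $b$, we use the standard estimates
\begin{equation}\label{eq:exp}
 \|e^{ia}-e^{ib}\|\leq\|a-b\|,\qquad \|e^{ia}e^{ib}-e^{i(a+b)}\|\leq\|a\|\,\|b\| .
\end{equation}

Recall that $\dimnuc(A)\leq d$ if the identity map of $A$ is a point-norm limit of maps $\sum_{l=0}^d\varphi_l\circ\psi_l$, where the $F_l$ are finite dimensional $C^*$-algebras, the $\psi_l\colon A\to F_l$ are completely positive contractions, and the $\varphi_l\colon F_l\to A$ are completely positive contractions of order zero. If one can also arrange that $\sum_l\varphi_l(1)\leq 1$, then $\dr(A)\leq d$.

An \emph{order zero map} will always mean a completely positive contraction $\varphi\colon F\to A$ of order zero with $F$ finite dimensional. By \cite{WZ-orderzero}, there is a homomorphism $\pi\colon F\to A^{**}$ whose image commutes with $\varphi(1)$ and which satisfies $\varphi(x)=\varphi(1)\pi(x)$. Moreover, $\Phi(f\otimes x)=f(\varphi(1))\pi(x)$ defines a homomorphism $\Phi\colon C_0((0,1],F)\to A$. Note that
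\[
 \varphi(x)\pi(y)=\varphi(xy),\qquad \varphi(x)\varphi(y)=\varphi(1)\varphi(xy).
\]

The next two lemmas are routine; arguments of this kind appear in \cite{KW,WZ}.

\begin{lem}\label{lem:cutdown}
Suppose $\dimnuc(A)\leq d$. Let $G\subset A$ be finite and let $\eta>0$. The maps $\psi_l$ and $\varphi_l$ can be chosen so that the positive contractions $e_l=\varphi_l(\psi_l(1))$ satisfy $\|\sum_le_l-1\|<\eta$ and
\[
 \|\varphi_l(\psi_l(a))-e_la\|<\eta,\qquad \|\varphi_l(\psi_l(a))-ae_l\|<\eta\qquad(a\in G).
\]
If $\dr(A)\leq d$, we can require in addition that $\|\varphi_l(1)-e_l\|<\eta$.
\end{lem}

\begin{proof}
Represent $A$ faithfully and unitally on a Hilbert space. Write $\theta_l=\varphi_l\circ\psi_l$ in Stinespring form, $\theta_l(x)=V_l^*\sigma_l(x)V_l$, with $\sigma_l$ unital and $\|V_l\|\leq1$. For $a\in A$, put $T_l=\sigma_l(a)V_l-V_la$. Then $\theta_l(a)-e_la=V_l^*T_l$, and with $\theta=\sum_l\theta_l$ we have
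\[
 \sum_lT_l^*T_l=\theta(a^*a)-\theta(a^*)a-a^*\theta(a)+a^*\theta(1)a .
\]
The right hand side tends to zero as $\theta$ tends to the identity map. This gives the first displayed inequality, and the second follows by applying the first to $a^*$. Finally, if $\sum_j\varphi_j(1)\leq1$ then $0\leq\varphi_l(1)-e_l\leq 1-\sum_je_j$.
\end{proof}

\begin{lem}\label{lem:blocks}
Let $\varphi\colon F\to A$ be an order zero map and let $\delta>0$. Let $q$ be the sum of the minimal central projections $p\in F$ for which $\|\varphi(p)\|\geq\delta$. Then for all $x\in F$,
\[
 \|\varphi((1-q)x)\|\leq\delta\|x\|,\qquad \delta^2\|qx\|\leq\|\varphi(1)\varphi(x)\| .
\]
\end{lem}

\begin{proof}
Distinct matrix summands have orthogonal images. The image of a summand $pF$ generates the tensor product $C^*(\varphi(p))\otimes pF$, in which $\varphi(x)=\varphi(p)\otimes x$. Hence $\|\varphi(x)\|=\|\varphi(p)\|\|x\|$ and $\|\varphi(1)\varphi(x)\|=\|\varphi(p)\|^2\|x\|$ for $x\in pF$.
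\end{proof}

We also need a well-known description of $\CU(A)$; compare \cite{dlHS}.

\begin{lem}\label{lem:CU}
The space $A_0$ is the closed real linear span of the elements $a-vav^*=[v^*,va]$, with $a\in A_{\sa}$ and $v\in\U_0(A)$. The group $\CU(A)$ is the closed subgroup generated by $\exp(iA_0)$, and $a\mapsto e^{ia}\CU(A)$ is a homomorphism from $A_{\sa}$ to $\U_0(A)/\CU(A)$.
\end{lem}

\begin{proof}
If a bounded self-adjoint functional is invariant under $\U_0(A)$, then so are the two parts of its Jordan decomposition. They are therefore traces. The first claim follows by the Hahn--Banach theorem.

By Trotter's formula, $a\mapsto e^{ia}\CU(A)$ is a continuous homomorphism. It vanishes on each $a-vav^*$, and hence on $A_0$. So $\CU(A)$ contains the closed normal subgroup $N$ generated by $\exp(iA_0)$. For $a\in A_{\sa}$ and $c\in A_0$, we have $(e^{ia/m}e^{ic/m})^m\in e^{ia}N$, and so $e^{i(a+c)}\in e^{ia}N$. Taking $c=vav^*-a$ shows that $\U_0(A)/N$ is abelian. Thus $\CU(A)\subset N$.
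\end{proof}

Two theorems about matrices will be used without proof. The second is needed only for the statement about commutators in Theorem \ref{thm:dr}. It is a special case of the connectedness theorem for group valued moment maps.

\begin{thm}[{\cite{Lin-almost}}]\label{thm:Lin}
For all $R,\gamma>0$ there is $\kappa>0$ with the following property. For every $n$, if $x,y\in M_n$ are self-adjoint, have norm at most $R$ and satisfy $\|[x,y]\|\leq\kappa$, then there are commuting self-adjoint $x',y'\in M_n$ with $\|x-x'\|\leq\gamma$ and $\|y-y'\|\leq\gamma$.
\end{thm}

\begin{thm}[{\cite[Theorem 7.2]{AMM}}]\label{thm:AMM}
The map $\SU(n)\times\SU(n)\to\SU(n)$ given by $(v,w)\mapsto vwv^*w^*$ has connected fibers.
\end{thm}

\section{Lifting paths of unitary matrices}\label{sec:matrices}

\begin{defn}
Let $\mu\colon Y\to Z$ be a continuous map into a metric space. We say that $\mu$ \emph{approximately lifts paths} if, for any $y\in Y$, any path $w\colon[0,1]\to Z$ with $w(0)=\mu(y)$ and any $\gamma>0$, there is a path $\xi\colon[0,1]\to Y$ with $\xi(0)=y$ and $\dist(\mu(\xi(s)),w(s))<\gamma$ for all $s$.
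\end{defn}

This property passes to finite products. When verifying it, we are free to begin by moving $y$ along any path whose image stays close to $w(0)$, since that path can be traversed in an arbitrarily short time.

Call a unitary matrix \emph{regular} if its eigenvalues are distinct. The matrices which are not regular form a finite union of submanifolds of codimension at least three, both in $\U(n)$ and in $\SU(n)$. Indeed, those with multiplicities $m_1,\ldots,m_k$ have codimension $\sum_j(m_j^2-1)$. By general position, a path which starts at a regular matrix can be uniformly approximated by paths of regular matrices with the same initial point.

Along a path $u(s)$ of regular matrices, the eigenprojections and eigenvalues vary continuously. So every self-adjoint $b$ with $e^{ib}=u(0)$ extends to a continuous self-adjoint path $b(s)$ with $e^{ib(s)}=u(s)$. Suppose that the path lies in $\SU(n)$, that $b$ is traceless, and that the spectrum of $b$ has diameter less than $2\pi$. Both properties then persist: the trace takes values in $2\pi\Z$, and no two eigenvalues of $b(s)$ can differ by $2\pi$. In particular $\|b(s)\|<2\pi$. Logarithms of this kind are used in the same way in \cite{Phillips-howmany,Lin-Z}.

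From now on we put $r=2\pi/3$.

\begin{prop}\label{prop:lifting}
Let $B$ be the set of traceless self-adjoint $n\times n$ matrices of norm less than $r$. The following maps approximately lift paths:
\begin{enumerate}
 \item\label{lift-1} $(M_n)_{\sa}\to\U(n)$, given by $b\mapsto e^{ib}$;
 \item\label{lift-2} $B^3\to\SU(n)$, given by $(b_1,b_2,b_3)\mapsto e^{ib_1}e^{ib_2}e^{ib_3}$;
 \item\label{lift-3} $\U(n)^2\to\SU(n)$, given by $(v,w)\mapsto vwv^*w^*$.
\end{enumerate}
\end{prop}

\begin{proof}
For (\ref{lift-1}), move $b$ slightly so that $e^{ib}$ is regular. Approximate the given path by a path of regular matrices which starts there, and continue the logarithm.

For (\ref{lift-2}), define $p\colon[0,3]\to\SU(n)$ by $p(0)=1$ and
\[
 p(j-1+t)=p(j-1)e^{itb_j}\qquad(0\leq t\leq1,\ j=1,2,3).
\]
After a small move of the $b_j$, we may assume that $p(t)$ is regular for all $t>0$. To see this, first give $b_1$ distinct eigenvalues. For $j=2,3$ in turn, the map $b\mapsto p(j-1)e^{itb}$ is a submersion on $B$ for each $0<t\leq1$. By parametric transversality, the $j$-th segment consists of regular matrices for almost every choice of $b_j$.

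Let $h(t)$ be the continuous logarithm of $p(t)$ which equals $tb_1$ on $[0,1]$. It is traceless, and its spectrum has diameter less than $2\pi$. Put $r_0=\max_j\|b_j\|<r$. On the $j$-th segment, an eigenvalue of $h(t)$ with unit eigenvector $\zeta$ has derivative $\langle b_j\zeta,\zeta\rangle$. Therefore $\|h(t)\|\leq r_0t$. For $1\leq t\leq3$, define a path $W_t\colon[0,3]\to\SU(n)$ by
\[
 W_t(x)=\begin{cases} e^{ixh(t)/t}, & 0\leq x\leq t,\\ p(x), & t\leq x\leq 3.\end{cases}
\]
It runs from $1$ to $p(3)$ with speed at most $r_0$. Hence $W_t(j-1)^*W_t(j)$ moves every unit vector through an angle of at most $r_0<\pi$. We can thus write it uniquely as $e^{ib_j(t)}$ with $\|b_j(t)\|\leq r_0$. The matrix $b_j(t)$ depends continuously on $t$ and equals $b_j$ at $t=1$, so it is traceless. We have found a path in $B^3$, with constant image $p(3)$, from $(b_1,b_2,b_3)$ to the triple whose entries are all $h(3)/3$.

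Now approximate the given path by a path of regular matrices in $\SU(n)$ which starts at $p(3)$. Let $g(s)$ be its logarithm with $g(0)=h(3)$. This is traceless and has norm less than $2\pi$, so the triples with all entries equal to $g(s)/3$ complete the lift.

Let $\mu$ be the map in (\ref{lift-3}). It is surjective, because a diagonal matrix in $\SU(n)$ is the commutator of a diagonal unitary and a cyclic permutation. Each fiber is obtained from a fiber in Theorem \ref{thm:AMM} by multiplying $v$ and $w$ by scalars, so it is connected. By compactness, the preimage of a connected open set is connected, and hence path connected. Given a path $u(s)$ in $\SU(n)$, choose $0=s_0<\cdots<s_m=1$ so that each $u([s_{j-1},s_j])$ lies in a connected open set $O_j$ of diameter less than $\gamma$. Choose $y_j\in\mu^{-1}(u(s_j))$, with $y_0$ the prescribed point, and join $y_{j-1}$ to $y_j$ inside $\mu^{-1}(O_j)$.
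\end{proof}

\section{Cones adapted to self-adjoint elements}\label{sec:cones}

The following notion expresses that an element of $A$ acts on a cone approximately as a matrix.

\begin{defn}
Let $\varphi\colon F\to A$ be an order zero map and let $a\in A_{\sa}$. An \emph{$\eta$-model} for $a$ with respect to $\varphi$ is an element $b\in F_{\sa}$ such that $\|a\varphi(1)-\varphi(b)\|\leq\eta$.
\end{defn}

We impose no bound on $\|b\|$. We first show that in finite nuclear dimension, each cone can be made to carry a model for one prescribed element.

\begin{prop}\label{prop:dimnuc-models}
Suppose $\dimnuc(A)\leq d$. Let $h_0,\ldots,h_d,k_0,\ldots,k_d\in A_{\sa}$, let $G\subset A$ be finite and let $\eta>0$. Then there are positive contractions $e_l\in A$, order zero maps $\varphi_l\colon F_l\to A$ and elements $c_l\in(F_l)_{\sa}$, for $l=0,\ldots,d$, such that
\begin{enumerate}
 \item\label{mod-1} $\|\sum_le_l-1\|<\eta$, and $\|[e_l,g]\|<\eta$ for all $g\in G$;
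 \item\label{mod-2} $h_l$ has an $\eta$-model with respect to $\varphi_l$;
 \item\label{mod-3} $\|c_l\|\leq\|k_l\|$ and $\|\varphi_l(c_l)-e_lk_l\|<\eta$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $R\geq1$ be a bound for the norms of the $h_l$ and $k_l$. Choose $\delta\in(0,1)$, and then $\gamma\in(0,\delta)$, so that
\[
 R\delta+2R\sqrt{2\delta}<\eta/2,\qquad (1+R)\gamma/\delta<\eta/2 .
\]
Let $\kappa$ be given by Theorem \ref{thm:Lin} for $R$ and $\gamma$, and put $\eta_0=\min\{\eta\delta/2,\kappa\delta^2/2\}$. Apply Lemma \ref{lem:cutdown} with tolerance $\eta_0$ to the set consisting of $G$, the $h_l$ and the $k_l$. The resulting elements $e_l$ satisfy (\ref{mod-1}). We will obtain the other two conditions by restricting each order zero map to a corner. Fix $l$ and drop it from the notation.

Let $q\in F$ be the central projection from Lemma \ref{lem:blocks}, and put $x=q\psi(1)$ and $y=q\psi(h)$. Multiplying $he-\varphi(\psi(h))$ on the right by $\pi(q)$ gives
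\begin{equation}\label{eq:xy}
 \|h\varphi(x)-\varphi(y)\|\leq\eta_0 .
\end{equation}
We have
\[
 \varphi(1)\varphi([x,y])=\varphi(x)\big(\varphi(y)-h\varphi(x)\big)-\big(\varphi(y)-\varphi(x)h\big)\varphi(x),
\]
and this has norm at most $2\eta_0$, by \eqref{eq:xy} and its adjoint. Lemma \ref{lem:blocks} now yields $\|[x,y]\|\leq2\eta_0/\delta^2\leq\kappa$. Applying Theorem \ref{thm:Lin} in each matrix summand, we find commuting self-adjoint $x',y'\in qF$ within $\gamma$ of $x$ and $y$.

Let $p\leq q$ be the spectral projection of $x'$ for $[\delta,\infty)$. Let $z$ be the inverse of $x'p$ in $pFp$, so that $\|z\|\leq1/\delta$. Since $x'$ and $y'$ commute, $b=y'z$ is a self-adjoint element of $pFp$. By \eqref{eq:xy},
\[
 \|h\varphi(p)-\varphi(b)\|=\big\|\big(h\varphi(x')-\varphi(y')\big)\pi(z)\big\|\leq\frac{\eta_0+(1+R)\gamma}{\delta}<\eta .
\]
Thus $b$ is an $\eta$-model for $h$ with respect to the restriction of $\varphi$ to $pFp$.

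Put $c=p\psi(k)p$, so that $\|c\|\leq\|k\|$. The Schwarz inequality gives $\psi(k)^2\leq\psi(k^2)\leq R^2\psi(1)$. Therefore
\[
 \|\psi(k)(q-p)\|^2\leq R^2\|(q-p)x(q-p)\|\leq R^2(\delta+\gamma)\leq2R^2\delta ,
\]
and so $\|q\psi(k)-c\|\leq2R\sqrt{2\delta}$. Using Lemma \ref{lem:blocks} once more, we get
\[
 \|\varphi(c)-ek\|\leq2R\sqrt{2\delta}+R\delta+\eta_0<\eta .
\]
The restriction of $\varphi$ to $pFp$ is the required map.
\end{proof}

In finite decomposition rank, a whole finite set can be modelled on each cone.

\begin{prop}\label{prop:dr-models}
Suppose $\dr(A)\leq d$. Let $H\subset A_{\sa}$ be finite and let $\eta>0$. Then there are order zero maps $\varphi_0,\ldots,\varphi_d$ with $\|\sum_l\varphi_l(1)-1\|<\eta$ such that every $a\in H$ has an $\eta$-model of norm at most $\|a\|+\eta$ with respect to each $\varphi_l$. If $a\in A_0$, the models can be taken to be traceless.
\end{prop}

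\begin{proof}
By Lemma \ref{lem:CU}, each $a\in H\cap A_0$ is within $\eta/2$ of a finite sum of commutators $[x,y]$. Let $G$ consist of $H$ and of the elements $x,y,xy,yx$ for all the pairs which occur. Fix $0<\delta<\eta/(2d+2)$, and apply Lemma \ref{lem:cutdown} to $G$ with tolerance $\eta_0$. Below, $o(1)$ denotes a term which tends to zero with $\eta_0$, at a rate depending only on the data already fixed.

Fix $l$ and drop it from the notation. Put $t=\varphi(1)$, and let $q$ be as in Lemma \ref{lem:blocks}. For $a\in G$, the element $\varphi(\psi(a))$ equals both $at+o(1)$ and $ta+o(1)$. For each of our pairs $x,y$, in either order, it follows that
\[
 \varphi(1)\varphi\big(\psi(x)\psi(y)-\psi(xy)\big)=(tx)(yt)-t(xyt)+o(1)=o(1).
\]
By Lemma \ref{lem:blocks}, $q\psi(xy)=q\psi(x)\psi(y)+o(1)$. Consequently, for $a\in H\cap A_0$, the normalized trace of $q\psi(a)$ in each summand of $qF$ has modulus at most $\eta/2+o(1)$.

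Replace $\varphi$ by its restriction to $qF$. Multiplication by $\pi(q)$ shows that $a\varphi(q)-\varphi(q\psi(a))=o(1)$ for $a\in H$. As a model for $a$ we take $q\psi(a)$, after subtracting its normalized trace in each summand if $a\in A_0$. Finally, $\|\sum_l\varphi_l(q_l)-1\|\leq(d+1)\delta+o(1)$. All the requirements hold once $\eta_0$ is small enough.
\end{proof}

\section{Absorbing a unitary supported in a cone}\label{sec:absorb}

In this section we fix an order zero map $\varphi\colon F\to A$, with associated homomorphism $\Phi$, and a number $\delta\in(0,1)$. We view elements of $F$ as constant functions in $C([0,1],F)$. Let $J\subset C([0,1],F)$ be the ideal of functions which vanish on $[0,\delta]$. Let $D$ be the set of pairs $(x,X)\in A\oplus C([0,1],F)$ such that
\[
 x\Phi(Z)=\Phi(XZ)\quad\text{and}\quad\Phi(Z)x=\Phi(ZX)\qquad\text{for all }Z\in J .
\]
Then $D$ is a unital $C^*$-subalgebra, and $\{(\Phi(Z),Z)\mid Z\in J\}$ is a closed ideal in $D$. We write $\equiv$ for congruence modulo this ideal. It is preserved by products, adjoints and continuous functional calculus.

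\begin{lem}\label{lem:congruence}
Suppose $(x,X)\equiv(y,Y)$ in $D$. Then $\|x-y\|\leq\|X-Y\|$. If both pairs are self-adjoint, then also $\|y\|\leq\max\{\|x\|,\|X\|,\|Y\|\}$.
\end{lem}

\begin{proof}
The first claim holds because $x-y=\Phi(X-Y)$. For the second, let $M$ be the maximum and put $f(s)=\max\{|s|-M,0\}$. Then $(f(y),0)\equiv(0,0)$, so $f(y)=0$ by the first claim.
\end{proof}

A model becomes exact on $J$ after a small perturbation.

\begin{lem}\label{lem:exact}
If $b$ is an $\eta$-model for $a\in A_{\sa}$, then there is $a'\in A_{\sa}$ such that $(a',b)\in D$ and $\|a-a'\|\leq4\eta/\delta$.
\end{lem}

\begin{proof}
Choose continuous functions $f,g\colon[0,1]\to[0,1]$ such that $f=0$ on $[0,\delta/2]$, $f=1$ on $[\delta,1]$, $g(0)=0$ and $g=1$ on $[\delta/2,1]$. Put $t=\varphi(1)$, $y=a-\Phi(gb)$ and $\tilde f(s)=f(s)/s$. Then
\[
 yf(t)=af(t)-\Phi(fb)=\big(a\varphi(1)-\varphi(b)\big)\tilde f(t),
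\]
so $\|yf(t)\|\leq2\eta/\delta$. Define
\[
 a'=\Phi(gb)+(1-f(t))\,y\,(1-f(t)).
\]
Then $a-a'=yf(t)+f(t)y(1-f(t))$ has norm at most $4\eta/\delta$. For $Z\in J$ we have $(1-f(t))\Phi(Z)=0$, and so $a'\Phi(Z)=\Phi(bZ)$. The other identity follows by taking adjoints.
\end{proof}

Corresponding to the three maps in Proposition \ref{prop:lifting}, we consider three subsets of $\U_0(A)$:
\begin{align*}
 S_1&=\{e^{ih}\mid h\in A_{\sa}\},\\
 S_2&=\{e^{ia_1}e^{ia_2}e^{ia_3}\mid a_j\in A_0,\ \|a_j\|<r\},\\
 S_3&=\{vwv^*w^*\mid v,w\in\U_0(A)\}.
\end{align*}

\begin{prop}\label{prop:absorb}
Let $c\in F_{\sa}$ and $\eta>0$, and put $\beta=4\eta/\delta$.
\begin{enumerate}
 \item\label{abs-1} If $h\in A_{\sa}$ has an $\eta$-model, then
 \[
  \dist\big(e^{ih}e^{i\varphi(c)},S_1\big)\leq\beta+\delta\|c\| .
 \]
 \item\label{abs-2} Suppose that $c$ is traceless. If $a_1,a_2,a_3\in A_0$ satisfy $\|a_j\|+\beta<r$ and have traceless $\eta$-models of norm less than $r$, then
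 \[
  \dist\big(e^{ia_1}e^{ia_2}e^{ia_3}e^{i\varphi(c)},S_2\big)\leq9\beta+\delta\|c\| .
 \]
 \item\label{abs-3} Suppose that $c$ is traceless. If each of $v$ and $w$ is a product of $m$ unitaries $e^{ia}$, where every exponent $a$ has an $\eta$-model, then
 \[
  \dist\big(vwv^*w^*e^{i\varphi(c)},S_3\big)\leq4m\beta+\delta\|c\| .
 \]
\end{enumerate}
\end{prop}

\begin{proof}
Define $Z\in J$ by $Z(s)=\max\{s-\delta,0\}\,c$. Then
\begin{equation}\label{eq:Z}
 \|e^{i\varphi(c)}-e^{i\Phi(Z)}\|\leq\delta\|c\|,\qquad (e^{i\Phi(Z)},e^{iZ})\equiv(1,1).
\end{equation}
Let $\gamma>0$ be arbitrary. In each case we apply Proposition \ref{prop:lifting} on the interval $[\delta,1]$, in every matrix summand of $F$, and extend the lift so that it is constant on $[0,\delta]$.

(\ref{abs-1}) Let $b$ be a model for $h$, and let $h'$ be given by Lemma \ref{lem:exact}. There is a self-adjoint $X\in C([0,1],F)$ such that $X-b\in J$ and $\|e^{iX}-e^{ib}e^{iZ}\|<\gamma$. Put $h''=h'+\Phi(X-b)$. Then $(h'',X)\equiv(h',b)$, and hence
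\[
 (e^{ih''},e^{iX})\equiv\big(e^{ih'}e^{i\Phi(Z)},e^{ib}e^{iZ}\big).
\]
Lemma \ref{lem:congruence} gives $\|e^{ih''}-e^{ih'}e^{i\Phi(Z)}\|<\gamma$. By \eqref{eq:exp} and \eqref{eq:Z}, the distance from $e^{ih}e^{i\varphi(c)}$ to $e^{ih''}$ is less than $\beta+\delta\|c\|+\gamma$.

(\ref{abs-2}) Let $b_j$ be the given models, and let $a_j'$ be given by Lemma \ref{lem:exact}. Note that $\|a_j'\|<r$. There are self-adjoint functions $X_j$ with traceless values such that $\|X_j\|<r$, $X_j-b_j\in J$ and
\[
 \|e^{iX_1}e^{iX_2}e^{iX_3}-e^{ib_1}e^{ib_2}e^{ib_3}e^{iZ}\|<\gamma .
\]
Put $a_j''=a_j'+\Phi(X_j-b_j)$. As in (\ref{abs-1}), the product $e^{ia_1''}e^{ia_2''}e^{ia_3''}$ is within $3\beta+\delta\|c\|+\gamma$ of $e^{ia_1}e^{ia_2}e^{ia_3}e^{i\varphi(c)}$. Lemma \ref{lem:congruence} also shows that $\|a_j''\|<r$.

A function in $J$ with traceless values is a finite sum of commutators in $J$. Hence $\tilde a_j=a_j+\Phi(X_j-b_j)$ belongs to $A_0$. It is within $\beta$ of $a_j''$. So $\frac{r}{r+\beta}\tilde a_j$ is an element of $A_0$ which has norm less than $r$ and is within $2\beta$ of $a_j''$. Replacing the three exponents by these elements gives an element of $S_2$, at a further cost of at most $6\beta$.

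(\ref{abs-3}) Write $\mu(v,w)=vwv^*w^*$. Applying Lemma \ref{lem:exact} to every exponent, we obtain unitaries $(v',v_0),(w',w_0)\in D$, where $v_0,w_0\in\U(F)$ and where $v',w'\in\U_0(A)$ are within $m\beta$ of $v,w$. There are unitaries $V,W\in C([0,1],F)$ such that $V-v_0\in J$, $W-w_0\in J$ and
\[
 \|\mu(V,W)-\mu(v_0,w_0)e^{iZ}\|<\gamma .
\]
Put
\[
 v''=v'+\Phi(V-v_0)=v'\big(1+\Phi(v_0^*V-1)\big),
\]
and define $w''$ in the same way. The unitary $v_0^*V$ equals $1$ at $0$, so it is connected to $1$ in the unitization of $C_0((0,1],F)$. Thus $v''\in\U_0(A)$, and likewise $w''\in\U_0(A)$. Since $(v'',V)\equiv(v',v_0)$ and $(w'',W)\equiv(w',w_0)$, Lemma \ref{lem:congruence} gives
\[
 \|\mu(v'',w'')-\mu(v',w')e^{i\Phi(Z)}\|<\gamma .
\]
The estimate follows from \eqref{eq:Z} and $\|\mu(v,w)-\mu(v',w')\|\leq4m\beta$.
\end{proof}

\section{The main results}\label{sec:main}

For $S\subset\U_0(A)$, we write $S^{d+1}$ for the set of products of $d+1$ elements of $S$. The next lemma carries out the iteration. Its last step is the familiar argument that a closed set is invariant under a flow to which it is tangent; see \cite{Brezis}.

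\begin{lem}\label{lem:iteration}
Let $S\subset\U_0(A)$ contain $1$, and let $L\subset A_{\sa}$ be a real subspace which is invariant under conjugation by $\U_0(A)$. Suppose that for all $v_0,\ldots,v_d\in S$, all $k_0,\ldots,k_d\in L$, every finite set $G\subset A$ and every $\eta>0$, there are positive contractions $e_l\in A$ and elements $x_l\in A_{\sa}$ such that
\begin{enumerate}
 \item\label{it-1} $\|\sum_le_l-1\|<\eta$, and $\|[e_l,g]\|<\eta$ for all $g\in G$;
 \item\label{it-2} $\|x_l-e_lk_l\|<\eta$;
 \item\label{it-3} $\dist(v_le^{ix_l},S)<\eta$.
\end{enumerate}
Then the closure of $S^{d+1}$ contains the closed subgroup generated by $\exp(iL)$.
\end{lem}

\begin{proof}
Let $w=v_0\cdots v_d\in S^{d+1}$ and let $k\in L$. Put $g_l=v_{l+1}\cdots v_d$, with $g_d=1$. Apply the hypothesis with $k_l=g_lkg_l^*$ and $G=\{g_0,\ldots,g_d\}$, and put $y_l=g_l^*x_lg_l$. Then
\[
 (v_0e^{ix_0})(v_1e^{ix_1})\cdots(v_de^{ix_d})=w\,e^{iy_0}e^{iy_1}\cdots e^{iy_d},
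\]
and by (\ref{it-3}) this unitary is within $(d+1)\eta$ of $S^{d+1}$. By (\ref{it-1}) and (\ref{it-2}), we have $\|y_l\|\leq\|k\|+\eta$ and $\|y_l-e_lk\|\leq\eta(1+\|k\|)$. Therefore
\[
 \Big\|\sum_ly_l-k\Big\|\leq(d+2)\eta(1+\|k\|).
\]
Repeated use of \eqref{eq:exp} gives
\[
 \|e^{iy_0}\cdots e^{iy_d}-e^{ik}\|\leq d^2(\|k\|+\eta)^2+(d+2)\eta(1+\|k\|).
\]
Letting $\eta\to0$, we obtain $\dist(we^{ik},S^{d+1})\leq d^2\|k\|^2$. This estimate is uniform in $w$. Since multiplication by a unitary is isometric, it follows that
\[
 \dist(ue^{ik},S^{d+1})\leq\dist(u,S^{d+1})+d^2\|k\|^2
\]
for all $u\in\U_0(A)$ and $k\in L$. Applying this $N$ times with $k/N$ in place of $k$, we get
\[
 \dist(ue^{ik},S^{d+1})\leq\dist(u,S^{d+1})+d^2\|k\|^2/N .
\]
As $N$ is arbitrary, the closure of $S^{d+1}$ is invariant under right multiplication by $\exp(iL)$. It also contains $1$, which proves the lemma.
\end{proof}

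\begin{thm}\label{thm:main}
Let $A$ be a unital $C^*$-algebra with $\dimnuc(A)\leq d$. Then the products $e^{ih_0}\cdots e^{ih_d}$, with $h_0,\ldots,h_d\in A_{\sa}$, are dense in $\U_0(A)$. That is,
\[
 \cer(A)\leq d+1+\eps .
\]
In particular, every element of $\U_0(A)$ is a product of $d+2$ exponentials.
\end{thm}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:iteration} for $S=S_1$ and $L=A_{\sa}$. Let $v_l=e^{ih_l}$, $k_l$, $G$ and $\eta$ be given. Choose $\delta\in(0,1)$ so that $\delta\|k_l\|<\eta/2$ for all $l$, and put $\eta'=\eta\delta/8$. Apply Proposition \ref{prop:dimnuc-models} with tolerance $\eta'$, and set $x_l=\varphi_l(c_l)$. Conditions (\ref{it-1}) and (\ref{it-2}) of Lemma \ref{lem:iteration} are then satisfied. Since $h_l$ has an $\eta'$-model with respect to $\varphi_l$, Proposition \ref{prop:absorb}(\ref{abs-1}) gives
\[
 \dist(v_le^{ix_l},S_1)\leq4\eta'/\delta+\delta\|k_l\|<\eta ,
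\]
which is condition (\ref{it-3}). As $\exp(iA_{\sa})$ generates $\U_0(A)$, the set $S_1^{d+1}$ is dense. The last assertion holds because a unitary close to $1$ is an exponential.
\end{proof}

\begin{thm}\label{thm:dr}
Let $A$ be a unital $C^*$-algebra with $\dr(A)\leq d$, and let $u\in\CU(A)$. Then:
\begin{enumerate}
 \item\label{dr-1} $\cel(u)\leq2\pi(d+1)$;
 \item\label{dr-2} $u$ is a norm limit of products of $d+1$ commutators of elements of $\U_0(A)$.
\end{enumerate}
\end{thm}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:iteration} for $L=A_0$, with $S$ equal to $S_2$ or $S_3$. Let $v_l\in S$, $k_l\in A_0$, $G$ and $\eta$ be given. If $S=S_2$, write each $v_l$ as in the definition of $S_2$. If $S=S_3$, write each $v_l$ as a commutator of two products of $m$ exponentials, with a common $m$. Let $H$ consist of all the exponents which occur, the $k_l$, and the real and imaginary parts of the elements of $G$. Choose $\delta\in(0,1)$ so that $\delta(\|k_l\|+1)<\eta/2$ for all $l$.

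Apply Proposition \ref{prop:dr-models} to $H$ with a tolerance $\eta'\in(0,1)$. Put $e_l=\varphi_l(1)$ and $x_l=\varphi_l(c_l)$, where $c_l$ is the traceless model for $k_l$ with respect to $\varphi_l$. Taking adjoints in the definition of a model shows that $\|x_l-e_lk_l\|\leq\eta'$, and that $\|[e_l,a]\|\leq2\eta'$ for $a\in H$. So conditions (\ref{it-1}) and (\ref{it-2}) of Lemma \ref{lem:iteration} hold when $\eta'$ is small. For small $\eta'$, the hypotheses of Proposition \ref{prop:absorb}(\ref{abs-2}), respectively (\ref{abs-3}), hold as well. In the former case this uses that the exponents have norm strictly less than $r$. We obtain
\[
 \dist(v_le^{ix_l},S)\leq C\eta'/\delta+\eta/2 ,
\]
with $C=36$, respectively $C=16m$. This is less than $\eta$ when $\eta'$ is small enough.

By Lemmas \ref{lem:iteration} and \ref{lem:CU}, $u$ lies in the closure of $S_2^{d+1}$ and in the closure of $S_3^{d+1}$. The second statement is (\ref{dr-2}). The first implies (\ref{dr-1}), because $\cel$ is continuous and is less than $3r=2\pi$ on $S_2$.
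\end{proof}

Thus, in finite decomposition rank, the exponential length of any unitary is determined up to an additive constant by its class in the abelian group $\U_0(A)/\CU(A)$.

\begin{cor}\label{cor:length}
Let $A$ be a unital $C^*$-algebra with $\dr(A)\leq d$. For $u\in\U_0(A)$, put
\[
 \nu(u)=\inf\{\|a\|\mid a\in A_{\sa},\ e^{-ia}u\in\CU(A)\}.
\]
Then $\nu(u)\leq\cel(u)\leq\nu(u)+2\pi(d+1)$.
\end{cor}

\begin{proof}
If $u=e^{ih_1}\cdots e^{ih_m}$ and $a=\sum_jh_j$, then $e^{-ia}u\in\CU(A)$ by Lemma \ref{lem:CU}. This gives the first inequality. The second follows from Theorem \ref{thm:dr} and $\cel(u)\leq\|a\|+\cel(e^{-ia}u)$.
\end{proof}

\begin{rmk}
Nuclear dimension does not increase on passing to matrix algebras, hereditary subalgebras or unitizations (\cite[Section 2]{WZ}). Hence, if $A$ is any $C^*$-algebra with $\dimnuc(A)\leq d$, unital or not, the bound $d+1+\eps$ holds simultaneously for the unitizations of all hereditary subalgebras of all the algebras $M_n(A)$.
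\end{rmk}

\end{document}
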